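\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}

\newcommand{\Cantor}{2^{\omega}}
\newcommand{\Ztwo}{\mathbb{Z}_2}
\newcommand{\Dtt}{\mathcal{D}_{\mathrm{tt}}}
\newcommand{\ltt}{\le_{\mathrm{tt}}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Automorphisms of the truth-table degrees]{A short proof that Baire
measurable functions induce only the trivial automorphism of the truth-table
degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kjos-Hanssen proved that an automorphism of the truth-table degrees is the
identity if it is induced on a comeager set by a continuous function. We give a
short, self-contained proof. It shows directly that, on some basic open set,
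the inducing function is the restriction of a computable injection. No coding
lemma is needed, and no function inducing the inverse automorphism is
constructed. In a separate final section we combine the same idea with
Anderson's cone theorem to show that the truth-table degrees have no nontrivial
automorphism at all.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Dtt$ be the partial order of truth-table degrees, and let $[X]$ denote
the degree of $X\in\Cantor$. We give a new proof of the following theorem.

\begin{theorem}[{Kjos-Hanssen \cite[Theorem 1.1]{KH}}]\label{thm:main}
Let $\pi$ be an automorphism of $\Dtt$. Suppose that $D\subseteq\Cantor$ is
comeager, $F\colon D\to\Cantor$ is continuous, and $[F(X)]=\pi[X]$ for all
$X\in D$. Then $\pi$ is the identity.
\end{theorem}

A Baire measurable function has a continuous restriction to a comeager set
\cite[8.38]{Kec}, so the theorem covers automorphisms induced by such functions.

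\subsection*{Previous work}
Anderson \cite{And} showed that every automorphism of $\Dtt$ is the identity on
a cone. The only earlier proof of Theorem~\ref{thm:main} that we know is the one
in \cite{KH}. It adapts OpenAI's proof that the Turing degrees are rigid, in the
form given by Marks; for those two works we rely on the account in \cite{KH}.
That proof first makes $2$-adic addition, subtraction and halving uniform by
Baire category. It then has two main parts.
\begin{enumerate}
\item A coding lemma recovers a real bit by bit from values of $F$ at generic
points, using a splitting bit, a bounded search, a conditional subtraction and
halving. This gives $\mathbf x\le\pi(\mathbf x)$ \cite[4.2--4.5]{KH}.
\item The graph of $\pi$ is shown to be Borel, using meets of generic joins and
Suslin's theorem. This yields a function inducing $\pi^{-1}$ on a comeager set,
to which the first part is applied again \cite[4.6--4.9]{KH}.
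\end{enumerate}

\subsection*{What is new}
Our proof uses neither part. It replaces them by two observations about
addition. First, once addition is uniform, $F$ extends continuously to a whole
basic open set. Second, a continuous map on the $2$-adic integers that carries
addition to a truth-table operation is, under mild conditions, automatically
computable and injective (Lemma~\ref{lem:add}). The reason is that any
coincidence between two of its values produces a period. Both inequalities
between $\pi(\mathbf x)$ and $\mathbf x$ then follow at once. The only
descriptive set theory used is the Baire category theorem.

From \cite{KH} and its sources we keep the $2$-adic integers and the
uniformization by category. We also keep two standard facts, both proved below:
Lemma~\ref{lem:remove}, an argument in the style of Kleene and Post \cite{KP},
and the inversion of a computable injection by compactness (compare
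\cite[Lemmas 4.4 and 6.3]{KH}). The extension step is modelled on the
Banach--Pettis proof of automatic continuity \cite[9.9, 9.10]{Kec}. The last
step is the observation, due to Jockusch and Posner \cite{JP} for Turing
degrees, that a comeager set is an automorphism base.

The whole proof is in Sections~\ref{sec:lemmas} and~\ref{sec:proof}.
Section~\ref{sec:wtt} notes that it also works for the weak truth-table degrees.
Section~\ref{sec:rigid} is a supplement, not used for Theorem~\ref{thm:main}.
There we combine the period idea with Anderson's theorem to settle the problem
left open in \cite[Question 1.6]{KH}.

\begin{theorem}\label{thm:rigid}
Every automorphism of $\Dtt$ is the identity.
\end{theorem}

This was previously known in $\mathrm{ZF}+\mathrm{AD}$ \cite[Theorem 1.4]{KH}.
We work in $\mathrm{ZFC}$.

\section{Two lemmas}\label{sec:lemmas}

A \emph{tt-functional} is a total computable map from a finite power of
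$\Cantor$ to $\Cantor$. Recall that $A\ltt B$ if and only if $A=\Phi(B)$ for
some tt-functional $\Phi$. There are countably many tt-functionals. Each has a
computable \emph{use} $u$: the first $n$ bits of the output depend only on the
first $u(n)$ bits of the inputs. An automorphism of $\Dtt$ preserves joins and
fixes the least degree $\mathbf 0$, which consists of the computable reals.

We identify $X\in\Cantor$ with the $2$-adic integer $\sum_nX(n)2^n\in\Ztwo$.
The ring operations are tt-functionals, the ordinary integers are computable
reals, and the basic open sets are the cosets of the subgroups $2^k\Ztwo$.
Since $\omega$ is dense in $\Ztwo$, \emph{a continuous function on $\Ztwo$ with
period $s$ is constant on each coset of $s\Ztwo$}. If $s\neq0$, there are only
finitely many such cosets.

\begin{lemma}\label{lem:remove}
If $[B]\le[A]\vee[Y]$ for a nonmeager set of $Y$, then $[B]\le[A]$.
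\end{lemma}

\begin{proof}
The countably many closed sets $\{Y:\Phi(A,Y)=B\}$, where $\Phi$ is a
tt-functional, cover a nonmeager set. So one of them has nonempty interior, and
therefore contains a computable $Y$.
\end{proof}

\begin{lemma}\label{lem:add}
Let $g\colon\Ztwo\to\Cantor$ be continuous with infinite range, and let $g(0)$
and $g(1)$ be computable. Suppose that some tt-functional $\Theta$ satisfies
\[
  g(S+T)=\Theta\bigl(g(S),g(T)\bigr)\qquad\text{for all }S,T\in\Ztwo .
\]
Then $g$ is a tt-functional, and some tt-functional is a left inverse of $g$.
In particular, $[g(T)]=[T]$ for all $T$.
\end{lemma}

\begin{proof}
\emph{$g$ is computable.} The recursion $g(i+1)=\Theta(g(i),g(1))$ computes
$g(i)$ uniformly in $i\in\omega$. Let $u$ be the use of $\Theta$. Given $n$,
search for $m$ with $g(2^m)\res u(n)=g(0)\res u(n)$. The search uses no oracle,
and it halts because $2^m\to0$ in $\Ztwo$. For every $T$,
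\[
  g(T+2^m)\res n=\Theta\bigl(g(T),g(2^m)\bigr)\res n
  =\Theta\bigl(g(T),g(0)\bigr)\res n=g(T)\res n .
\]
So $g(T)\res n=g(T\bmod 2^m)\res n$, which we can compute from $T\res m$.

\emph{$g$ is injective.} If $g(S)=g(S')$, then $g(S+T)=g(S'+T)$ for all $T$, so
$S-S'$ is a period of $g$. As $g$ has infinite range, $S=S'$.

\emph{$g$ has a computable left inverse.} Given $n$, the images under $g$ of
$\{T:T(n)=0\}$ and $\{T:T(n)=1\}$ are disjoint and compact. So for some $\ell$
the finite sets $L_i=\{g(T)\res\ell:T(n)=i\}$, $i=0,1$, are disjoint. Since $g$
is a tt-functional, we can compute these sets from $n$ and $\ell$, and so find
such an $\ell$. Put $\Gamma(A)(n)=1$ if and only if $A\res\ell\in L_1$. Then
$\Gamma$ is a tt-functional and $\Gamma(g(T))=T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Shrinking $D$, we may assume that it is a dense $G_\delta$ set.

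\step{Step 1: make addition uniform.}
Let $\Sigma=\{(X,Y,Z)\in\Ztwo^3:X+Y+Z=0\}$. Any two coordinates identify
$\Sigma$ with $\Ztwo^2$, so $\Sigma\cap D^3$ is a dense $G_\delta$ subset of
$\Sigma$. Each coordinate of a triple in $\Sigma$ is tt-reducible to the join
of the other two. Since $\pi$ preserves order and joins, each triple in
$\Sigma\cap D^3$ satisfies
\begin{equation}\label{eq:three}
\begin{aligned}
  F(X)&=\Phi_1\bigl(F(Y),F(Z)\bigr),\\
  F(Y)&=\Phi_2\bigl(F(X),F(Z)\bigr),\\
  F(Z)&=\Phi_3\bigl(F(X),F(Y)\bigr)
\end{aligned}
\end{equation}
for some tt-functionals $\Phi_1,\Phi_2,\Phi_3$. Each of the countably many
choices of functionals works on a closed subset of $\Sigma\cap D^3$. By the
Baire category theorem, one choice works on a nonempty relatively open subset.
Fix this choice. There are then a power of two $q$ and integers $a,b,c$ with
$a+b+c=0$ such that \eqref{eq:three} holds on
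$\Sigma\cap D^3\cap(U\times V\times W)$, where
\[
  U=a+q\Ztwo,\qquad V=b+q\Ztwo,\qquad W=c+q\Ztwo .
\]

\step{Step 2: extend $F$.}
Suppose that points $X_i\in D\cap U$ converge to some $X\in U$. Choose $Y\in V$
so that $Y$, $-X-Y$ and all the $-X_i-Y$ lie in $D$; these are countably many
comeager conditions on $Y$. Then
\[
  F(X_i)=\Phi_1\bigl(F(Y),F(-X_i-Y)\bigr)\longrightarrow
  \Phi_1\bigl(F(Y),F(-X-Y)\bigr).
\]
So $F(X_i)$ converges for every such sequence. Hence, for each $X\in U$, each
bit of $F$ is constant on the points of $D$ sufficiently near $X$. That is, $F$
extends continuously from $D\cap U$ to $U$. By symmetry the same holds for $V$
and $W$. Write $f$ for the extension to $U\cup V\cup W$. By density, $f$
satisfies \eqref{eq:three} on all of $\Sigma\cap(U\times V\times W)$.

\step{Step 3: $f$ takes computable values at integers.}
Let $X\in U$ be an integer. For comeager many $Y\in V$, both $Y$ and $-X-Y$ lie
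in $D$. Both have degree $[Y]$, so \eqref{eq:three} gives $[f(X)]\le\pi[Y]$,
that is, $\pi^{-1}[f(X)]\le[Y]$. By Lemma~\ref{lem:remove},
$\pi^{-1}[f(X)]=\mathbf 0$, so $f(X)$ is computable. By symmetry the same holds
for integers in $V$ and $W$.

\step{Step 4: apply Lemma~\ref{lem:add}.}
Put $g(T)=f(c-qT)$. By \eqref{eq:three}, for all $S,T\in\Ztwo$,
\[
  g(S+T)=\Phi_3\bigl(f(a+qS),f(b+qT)\bigr)
  =\Phi_3\Bigl(\Phi_1\bigl(f(b),g(S)\bigr),\,\Phi_2\bigl(f(a),g(T)\bigr)\Bigr).
\]
By Step~3, the reals $f(a)$, $f(b)$, $g(0)$ and $g(1)$ are computable. In
particular, the right side is a fixed tt-functional of $g(S)$ and $g(T)$. The
range of $g$ is infinite, because the uncountable set $D\cap W$ meets infinitely
many degrees and $\pi$ is injective. Lemma~\ref{lem:add} gives
$[f(c-qT)]=[T]=[c-qT]$ for all $T$. Hence
\[
  \pi[Z]=[F(Z)]=[Z]\qquad\text{for all }Z\in D\cap W .
\]

\step{Step 5: conclude.}
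Let $X$ be arbitrary. For comeager many $Z\in W$, both $Z$ and $Z+qX$ lie in
$D\cap W$. For these $Z$, the automorphism $\pi$ fixes
$[Z+qX]\vee[Z]=[X]\vee[Z]$, so $\pi[X]$ and $\pi^{-1}[X]$ both lie below
$[X]\vee[Z]$. By Lemma~\ref{lem:remove}, both lie below $[X]$. Therefore
$\pi[X]=[X]$. \qed

\section{Two other results of \cite{KH} from the same proof}\label{sec:wtt}

\subsection*{Local form of a continuous $F$}
Suppose that $D=\Cantor$, and let $O$ be a nonempty open set. Carrying out
Step~1 inside $\{(X,Y,Z)\in\Sigma:Z\in O\}$, we may take $W\subseteq O$. On $W$
we have $F(Z)=g((c-Z)/q)$. So $F$ agrees on $W$ with a tt-functional, and has
the left inverse $A\mapsto c-q\,\Gamma(A)$ there. This is the additional
conclusion of \cite[Theorem 1.3]{KH}.

\subsection*{Weak truth-table degrees}
As in \cite{KH}, a \emph{wtt-functional} is an oracle machine with a computable
use bound, restricted to the oracles on which it computes a real within that
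bound. Its domain is closed and it is continuous there, so its graph is closed.
Composing wtt-functionals, or substituting computable reals into them, gives
restrictions of wtt-functionals.

Now let $[X]$ be the wtt-degree of $X$, let $\Phi$, the $\Phi_i$ and $\Theta$ be
wtt-functionals, and read each equation as asserting that both sides are
defined. The closed sets in Lemma~\ref{lem:remove} and Step~1, and the limits in
Step~2, need only closed domains and continuity. In Lemma~\ref{lem:add},
$\Theta$ is evaluated only at pairs of values of $g$, where it is defined, so
the proof and the conclusion are unchanged. Thus the same proof gives
Theorem~\ref{thm:main} for the wtt-degrees.

\section{Supplement: proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

Only this section relies on an external result, the theorem of Anderson
\cite{And}: \emph{for every automorphism $\pi$ of $\Dtt$ there is a real $B$
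such that $\pi(\mathbf x)=\mathbf x$ for all $\mathbf x\ge[B]$.}

Fix $\pi$ and such a $B$. Call a function $f$ \emph{correct at $X$} if
$[f(X)]=\pi[X]$. Let $\mathcal F$ be the countable family of continuous maps
$X\mapsto\Phi(X,B)$, where $\Phi$ is a tt-functional. Since
\[
  \pi[X]\le\pi([X]\vee[B])=[X]\vee[B],
\]
at every $X$ some member of $\mathcal F$ is correct. We do not know that the set
where a given member is correct has the Baire property, and we will not need
this.

Fix $T\in\Ztwo$. We show that $[T]\le\pi[T]$. This suffices, since the same
result for $\pi^{-1}$ gives $\pi[T]\le[T]$.

\step{Step 1: uniform translations.}
For each pair $(X,Z)\in\Ztwo^2$, choose $h\in\mathcal F$ correct at $Z$. For
each $r\in\{1,T\}$, also choose $f_r\in\mathcal F$ correct at the product $rX$,
$e_r\in\mathcal F$ correct at $Z-rX$, and tt-functionals $\Phi_r,\Psi_r$ with
\begin{equation}\label{eq:two}
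  e_r(Z-rX)=\Phi_r\bigl(h(Z),f_r(rX)\bigr),\qquad
  h(Z)=\Psi_r\bigl(e_r(Z-rX),f_r(rX)\bigr).
\end{equation}
The functionals exist because $\pi$ preserves order and joins. There are
countably many possible choices, so one is made on a nonmeager set $E$ of pairs.
Fix this choice.

There are a power of two $q$ and cosets $U,W$ of $q\Ztwo$ such that $E$ is
nonmeager in every nonempty open subset of $U\times W$. (Otherwise the basic
open sets in which $E$ is meager would have dense union, and $E$ would be
meager.) Replace $E$ by $E\cap(U\times W)$. By continuity, \eqref{eq:two} holds
on all of $U\times W$. Its first equation at $(X,Z)$ and its second at
$(X',Z+r(X'-X))$ give
\begin{equation}\label{eq:translate}
  h\bigl(Z+r(X'-X)\bigr)
  =\Psi_r\Bigl(\Phi_r\bigl(h(Z),f_r(rX)\bigr),\,f_r(rX')\Bigr)
\end{equation}
for all $X,X'\in U$, $Z\in W$ and $r\in\{1,T\}$.

Call a triple $(X,Z,X')$ \emph{good} if $(X,Z)\in E$, the point $X'$ is the
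first coordinate of some pair in $E$, and $(X'-X)/q$ is odd. For each
$(X,Z)\in E$ there are nonmeager many such $X'$, because $E$ is nonmeager in
$(X+q+2q\Ztwo)\times W$. Applying $\pi^{-1}$ and then Lemma~\ref{lem:remove},
first to $X'$ and then to $X\oplus Z$, we obtain for all degrees
$\mathbf a,\mathbf b$:
\begin{equation}\label{eq:remove}
  \text{if }\mathbf b\le\pi\bigl(\mathbf a\vee[X]\vee[Z]\vee[X']\bigr)
  \text{ for all good triples, then }\mathbf b\le\pi(\mathbf a).
\end{equation}

\step{Step 2: periods.}
For each $n$, the set
\[
  \{S\in\Ztwo: h(Z+qS)\res n=h(Z)\res n\text{ for all }Z\in W\}
\]
is a subgroup, and it is open by uniform continuity. So it equals
$2^{p(n)}\Ztwo$ for some $p(n)\in\omega$. The function $p$ is unbounded.
Otherwise $h$ would have finite range on $W$, although it is correct at
uncountably many points of $W$.

Let $u$ be the use of $\Psi_1$. Suppose that $X,X'\in U$ and
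$f_1(X)\res u(n)=f_1(X')\res u(n)$. Comparing \eqref{eq:translate} for $r=1$
with its instance $X'=X$ shows that $(X'-X)/q\in2^{p(n)}\Ztwo$. So the strings
$f_1(X+qi)\res u(n)$, for $0\le i<2^{p(n)}$, are distinct. Hence
$p(n)\le u(n)$.

\step{Step 3: recovering $T$.}
Fix a good triple and put $\mathbf d=[X]\vee[Z]\vee[X']$. For $S\in\Ztwo$ let
\[
  g(S)=h\bigl(Z+S(X'-X)\bigr),\qquad A_S=\bigoplus_{i\in\omega}g(S+i).
\]
Iterating \eqref{eq:translate} with $r=1$ gives
$A_S\ltt g(S)\oplus f_1(X)\oplus f_1(X')$. Also $g(0)=h(Z)$, and
\eqref{eq:translate} with $r=T$ gives
$g(T)\ltt h(Z)\oplus f_T(TX)\oplus f_T(TX')$. As the triple is good, $h$ is
correct at $Z$ and each $f_r$ is correct at $rX$ and $rX'$. Therefore
\begin{equation}\label{eq:bounds}
  [A_0]\le\pi(\mathbf d),\qquad [A_T]\le\pi([T]\vee\mathbf d).
\end{equation}

Let $w_n(S)$ be the finite list of strings $g(S+i)\res n$, for
$0\le i<2^{u(n)}$. We can read $w_n(T)$ from $A_T$, and $w_n(i)$ for
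$i\in\omega$ from $A_0$. Since $(X'-X)/q$ is a unit, the periods of
$S\mapsto g(S)\res n$ are exactly the elements of $2^{p(n)}\Ztwo$. Since
$p(n)\le u(n)$, each list covers a full period. Thus
\begin{equation}\label{eq:phase}
  w_n(S)=w_n(S')\iff S\equiv S'\pmod{2^{p(n)}}.
\end{equation}

In particular, $p(n)$ is the least $m\le u(n)$ with $w_n(2^m)=w_n(0)$. This is a
bounded search, so the graph of $p$ is tt-reducible to $A_0$. As $p$ does not
depend on the good triple, \eqref{eq:bounds} and \eqref{eq:remove} with
$\mathbf a=\mathbf 0$ show that $p$ is computable.

Finally, to compute $T(j)$, find $n$ with $p(n)>j$; this needs no oracle. Then
output bit $j$ of the least $i<2^{p(n)}$ with $w_n(i)=w_n(T)$. This is correct by
\eqref{eq:phase}, and it becomes total on all oracles if we output $0$ when no
such $i$ exists. So $T\ltt A_0\oplus A_T$, and $[T]\le\pi([T]\vee\mathbf d)$ for
every good triple. By \eqref{eq:remove}, $[T]\le\pi[T]$. \qed

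\end{document}
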